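# σ-Finite Invariant Measures for All Multimodal Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every cycle of intervals of a $C^3$ interval map with non-flat critical points is shown to carry a σ-finite invariant measure equivalent to Lebesgue measure. Nothing is assumed about the critical orbits. In particular, no quadratic map is of type III.

## 1. Introduction

A statistical description of a dynamical system needs an invariant measure which sees the Lebesgue typical orbits. When there is no such probability measure one can still hope for a σ-finite one, which governs the relative frequencies of visits to different sets. A conservative ergodic system without even a σ-finite absolutely continuous invariant measure is said to be of *type III*. This work shows that type III does not occur among smooth interval maps with non-flat critical points.

Consider first the quadratic maps
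$$q_t(x)=-2tx^2+2t-1,\qquad x\in[-1,1],\quad t\in[0,1].$$
Let $\mathcal I$ be the set of parameters for which $q_t$ has no periodic attractor and is not infinitely renormalizable. Such a map has a *cycle of intervals*: a finite union $X$ of closed intervals which is mapped onto itself and contains a dense orbit. Almost every orbit in $X$ is dense, [L1], and Lebesgue measure on $X$ is conservative and ergodic, [BL].

Martens and Nowicki, [MN], found a geometrical condition which gives an absolutely continuous invariant probability measure. By Lyubich's work it holds for almost every $t\in\mathcal I$, see [L2]. The hypotheses on the critical orbit were later much weakened, also for multimodal maps, [BRSS]. They cannot be dropped: there are maps in $\mathcal I$ without such a probability measure, [J], and even without any physical measure, [HK1].

The study of σ-finite measures for the remaining maps goes back to Hofbauer and Keller, [HK2], and Martens, [M2]. Such a measure exists when the critical orbit is nowhere dense, because then some interval has bounded distortion along all its backward orbits. This argument is not available when the critical orbit is dense in $X$. Al-Khal, Bruin and Jakobson, [ABJ], constructed special unimodal maps which have a σ-finite measure giving infinite mass to every interval. To my knowledge the general case has remained open, even in the quadratic family.

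In neighbouring classes type III does occur. There are examples among $C^\infty$ circle diffeomorphisms, [K], and among $C^1$ expanding maps, [BH]. Moreover every multicritical circle homeomorphism without periodic points is of type III, [FG].

**Theorem A.** *For every $t\in\mathcal I$ the map $q_t$ has a σ-finite invariant measure $\mu$ equivalent to Lebesgue measure on $X$. It is unique up to a constant factor. If $\mu(E)<\infty$ and $0<\mu(E')<\infty$ then, for almost every $x\in X$,*
$$\lim_{n\to\infty}\frac{\#\{k<n\mid q_t^k(x)\in E\}}{\#\{k<n\mid q_t^k(x)\in E'\}}=\frac{\mu(E)}{\mu(E')}.$$

Neither the number nor the order of the critical points matters. A $C^1$ map $f:I\to I$ of a compact interval will be called *multimodal* if it has finitely many critical points, is $C^3$ away from them, and near each critical point $c$ satisfies
$$|f(x)-f(c)|=|\phi(x)|^{\alpha}.$$
Here $\alpha=\alpha(c)>1$ and $\phi$ is a $C^3$ diffeomorphism with $\phi(c)=0$. Inflection points and neutral periodic orbits are allowed.

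**Theorem B.** *Let $X$ be a cycle of intervals of a multimodal map. There is an invariant measure $\mu=h\,dx$ on $X$ whose density is finite almost everywhere and bounded away from zero. If the points with a dense orbit in $X$ have positive Lebesgue measure, then $\mu$ is conservative, ergodic and unique up to a constant factor.*

Theorem A follows from Theorem B, [L1] and Hopf's ratio ergodic theorem, [A].

**Corollary.** *Let $f$ be multimodal.*

1. *The restriction of Lebesgue measure to the conservative part of $f$ is equivalent to a σ-finite invariant measure.*
2. *For almost every $x$ in a cycle of intervals $X$,*
$$\sup_{n\ge0}\ \sum_{y\in X,\ f^n(y)=x}\frac1{|Df^n(y)|}<\infty .$$

The scheme of the proof is taken from [MN]. There one forms a nested sequence of intervals by repeatedly passing to the central domain of a first return map. An orbit is cut at its last visits to these intervals, which is the *Telemann decomposition*. The uniqueness of this decomposition, together with summable scaling factors, bounds a series of inverse derivatives.

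We use the opposite nest. At each step the return domains which pass over a critical point are discarded, and all others are kept. This gives open sets $A_0\supset A_1\supset\cdots$, and the *scaling factor* $\sigma_n$ is the proportion of $A_n$ covered by the discarded domains. The Telemann decomposition shows that the natural candidate for the invariant density is integrable over $\bigcap A_n$. The technical step is to prove that these scaling factors are *always* summable. In the conservative case this gives $\bigcap A_n$ positive measure.

Nice intervals, [M1], and the construction of densities as normalized limits of sums over inverse branches, [M2], are earlier tools which will also be used. The proof depends on the existence of nice intervals and does not answer the complex version of the problem.

**Question.** *Does every rational map which is conservative for the area on the sphere have an equivalent σ-finite invariant measure?*

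The general facts from interval dynamics which are needed are stated in the appendix.

## 2. Regular Return Domains

From here on $f$ is a fixed multimodal map and $X$ is one of its cycles of intervals. After enlarging $I$ and extending $f$ we may assume that $f(\partial I)\subset\partial I$ and that $X$ lies in the interior of $I$. Let $b$ be the number of critical points. Lebesgue measure is denoted by $|\cdot|$.

A *chain* is a sequence of open intervals $T_0,\dots,T_k$ in the interior of $I$ such that $T_i$ is a component of $f^{-1}(T_{i+1})$. Note that $f(\partial T_i)\subset\partial T_{i+1}$. The chain is *regular* if none of $T_0,\dots,T_{k-1}$ contains a critical point, and *critical* otherwise. For a regular chain $f^k:T_0\to T_k$ is a diffeomorphism. Its inverse is an *inverse branch on $T_k$ of order $k$*. Inverse branches are identified with their chains, and order $0$ is allowed.

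An open set $A$ is *nice* if the forward orbits of the endpoints of its components never meet $A$.

**Lemma 2.1.** *Let $A$ be nice and let $k\ge1$ be minimal with $f^k(x)\in A$. Let $T_0,\dots,T_k$ be the chain with $f^i(x)\in T_i$ for which $T_k$ is a component of $A$. Then*

1. *$T_1,\dots,T_{k-1}$ are disjoint from $A$, and $T_0\subset A$ if $x\in A$,*
2. *$T_0,\dots,T_{k-1}$ are pairwise disjoint,*
3. *$f^i(\partial T_0)\cap A=\emptyset$ for all $i\ge1$.*

*Proof.* For $i<k$ every point of $T_i$ is later mapped into $A$. So $T_i$ contains no endpoint of a component of $A$, and it is either contained in $A$ or disjoint from it. This gives 1).

If $y\in T_i\cap T_j$ with $i<j<k$, then $f^{k-j}(y)\in T_{k-j+i}\cap A$, which contradicts 1).

Finally, 3) follows from 1) for $i<k$ and from the niceness of $A$ for $i\ge k$. ∎ (Lemma 2.1)

The interval $T_0$ is an *entry domain* of $A$, and a *return domain* if it lies in $A$. It is called regular or critical according to its chain. Different return domains are disjoint, and by 3) every union of return domains is nice.

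**Lemma 2.2.** *Every open interval in $X$ contains the closure of a nice interval $V$, with endpoints $a_1,a_2$, which has the following property. There are $\lambda_1,\lambda_2>1$ and a collection*
$$\mathcal G=\{G_{i,m}\mid i=1,2,\ m\ge m_0\}$$
*of regular return domains of $V$ with*
$$|G_{i,m}|\asymp \operatorname{dist}(G_{i,m},a_i)\asymp\operatorname{dist}(G_{i,m},\partial V)\asymp\lambda_i^{-m}.$$
*The first return map has uniformly bounded distortion on these domains.*

*Proof.* By the Transitivity-Lemma there are two different hyperbolic repelling periodic orbits in the interior of $X$ which are not hit by any critical orbit. Take points $p_1,p_2$ on them. Let $q_i$ be twice the period of $p_i$ and put $\lambda_i=Df^{q_i}(p_i)$. In the given interval choose a point $x_0$ which is not periodic and not on the forward orbit of a critical point.

Let $N_i\subset X$ be a small interval around $p_i$ on which the local inverse $g_i$ of $f^{q_i}$ is a contraction. We may assume that $f^j(N_i)$, $0\le j\le q_i$, stays away from $x_0$. Each component of $N_i\setminus\{p_i\}$ contains an iterated preimage of $x_0$. The orbits from these four points to $x_0$ contain no critical point, and they meet $x_0$ only at the end.

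Hence a small interval $B\ni x_0$ has regular entry domains $B_i^\pm$, compactly contained in the two components of $N_i\setminus\{p_i\}$. Take $B$ disjoint from the sets $f^j(N_i)$, $0\le j\le q_i$.

Choose in $B$ an iterated preimage of $p_1$ and one of $p_2$. Their forward orbits are finite and disjoint. In the closed interval between the two chosen points there are consecutive points $a_1,a_2$ of the union of these orbits, with $a_i$ on the $i$-th orbit. The open interval $V$ between $a_1$ and $a_2$ is nice. Since $a_i$ is not periodic, we even have $f^j(a_i)\notin\overline V$ for all $j\ge1$.

Say $f^{k_i}(a_i)=p_i$. The map $f^{k_i}$ is a diffeomorphism near $a_i$. Pull $V$ back into $B_i^\pm$, then by $g_i^m$, and then by the local inverse of $f^{k_i}$ to a neighborhood of $a_i$. For one choice of the sign and all large $m$ the result $G_{i,m}$ lies in $V$ and the intermediate intervals avoid $V$. So $G_{i,m}$ is a regular return domain. The estimates hold because the iterates of the $C^2$ contraction $g_i$ have bounded distortion. ∎ (Lemma 2.2)

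Fix such $V$ and $\mathcal G$, with $V$ inside the interval $U$ of the Koebe-Lemma. Define nice sets $A_n$ as follows. Let $A_0=V$. Given $A_n$, denote its first return map by $R_n$ and let
$$A_{n+1}=\bigcup\{\text{regular return domains of }A_n\},\qquad S_n=\bigcup\{\text{critical return domains of }A_n\}.$$
The scaling factor of level $n$ is
$$\sigma_n=\frac{|S_n|}{|A_n|}.$$

The map $R_n$ sends each component of $A_{n+1}$ diffeomorphically onto a component of $A_n$. So each component $W$ of $A_n$ comes with a diffeomorphism
$$\pi_W=R_0\circ R_1\circ\dots\circ R_{n-1}:W\to V.$$
Write $\pi_W=f^{t(W)}$ and note that $t(W)\ge n$.

**Lemma 2.3.** *Let $W$ be a component of $A_n$.*

1. *For every $G\in\mathcal G$ the interval $\pi_W^{-1}(G)$ is a component of $A_{n+1}$.*
2. *$R_n(S_{n+1})\subset S_n$.*
3. *The points of $S_n\cap W$ need more than $t(W)$ steps to return to $A_n$.*

*Proof.* Let $T$ and $Q\subset R_n(T)$ be components of $A_{n+1}$. Then $T\cap R_n^{-1}(Q)$ is a return domain of $A_{n+1}$. Its chain lies inside the chain of $T$, so it is regular. This proves 1) by induction.

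It also shows that $R_n(x)\notin A_{n+1}$ for $x\in S_{n+1}$. Because $x$ returns to $A_{n+1}$, the point $R_n(x)$ must return to $A_n$. Hence it lies in $S_n$, which is 2).

Statement 3) is clear for $n=0$. Assume it at level $n$. Let $T$ be a component of $A_{n+1}$ with $R_n|T=f^k$ and $R_n(T)=W$. By 2), a point of $S_{n+1}\cap T$ needs more than $k+t(W)=t(T)$ steps to return to $A_{n+1}$. ∎ (Lemma 2.3)

## 3. Decay of the Scaling Factors

The aim of this section is

**Proposition 3.1.** *There exists $\theta<1$ such that $|S_n\cap W|\le\theta^{n+1}|W|$ for every component $W$ of $A_n$. In particular $\sigma_n\le\theta^{n+1}$.*

The image of a critical return domain may be a tiny part of the component in which it lands. However, it always reaches an endpoint of that component. This suggests the following notion. A measurable set $E$ is *$\delta$-thick* in an interval $T$, where $0<\delta\le1$, if
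$$|E\cap J|\ge\delta|J|$$
for every interval $J\subset T$ which shares an endpoint with $T$.

**Lemma 3.2.** *For every $\delta>0$ there exists $\delta'>0$ with the following property. Let $T_0,\dots,T_k$ be a chain and let $E$ be $\delta$-thick in $T_k$. Suppose that*

1. *the chain is regular and $T_k\subset V$, or*
2. *$T_0,\dots,T_{k-1}$ are pairwise disjoint.*

*Then $f^{-k}(E)$ is $\delta'$-thick in $T_0$.*

*Proof.* Assume first that the chain is regular, with inverse branch $\psi$. The Koebe-Lemma applies in both cases. Cut $T_k$ at the points at distance $\frac12(\delta/2)^j|T_k|$, $j\ge0$, from its endpoints. This gives consecutive intervals $I_j$, $j\in\mathbb Z$, with
$$|E\cap I_j|\ge\tfrac\delta2|I_j|.$$
Neighbouring intervals have comparable lengths, and $\psi$ has bounded distortion on $I_j\cup I_{j+1}$. The bounds depend only on $\delta$. Hence $f^{-k}(E)$ fills a definite part of each $\psi(I_j)$, and $|\psi(I_j)|\asymp|\psi(I_{j+1})|$.

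An interval sharing an endpoint with $T_0$ consists of whole intervals $\psi(I_j)$ and at most one partial one, which is adjacent to a whole one. So $f^{-k}(E)$ fills a definite part of it.

Next consider a single step $f:T_i\to T_{i+1}$, possibly critical, and let $E'$ be $\eta$-thick in $T_{i+1}$. If $J\subset T_i$ shares an endpoint with $T_i$, then $f(J)$ shares an endpoint with $T_{i+1}$. The Non-Flatness-Lemma gives
$$|f^{-1}(E')\cap J|\ge\frac{|E'\cap f(J)|}{\sup_J|Df|}\ge\frac{\eta\,|f(J)|}{\sup_J|Df|}\ge\frac\eta C|J|.$$

In case 2) at most $b$ of the intervals $T_0,\dots,T_{k-1}$ contain a critical point. The chain therefore splits into at most $b$ single steps and $b+1$ regular chains. Apply the two estimates to these pieces. ∎ (Lemma 3.2)

The critical domains of different levels will be compared by carrying them to $V$. For a component $W$ of $A_n$ let
$$D(W)=\pi_W(S_n\cap W)\subset V.$$

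**Lemma 3.3.** *There exists $\delta>0$ such that $V\setminus D(V)$ is $\delta$-thick in $V$ and the following holds for all $n\ge0$. If $T$ is a component of $A_{n+1}$ and $W=R_n(T)$, then $D(T)\subset D(W)$, and $V\setminus D(T)$ is $\delta$-thick in every component of $D(W)$.*

*Proof.* By Lemma 2.2, an interval $J\subset V$ sharing an endpoint with $V$ contains $b+1$ members of $\mathcal G$ of length comparable to $|J|$. So there is $\delta_0>0$ such that the union of $\mathcal G$ remains $\delta_0$-thick in $V$ after removing any $b$ members. This proves the first statement. The inclusion $D(T)\subset D(W)$ follows from Lemma 2.3(2), since $\pi_T=\pi_W\circ R_n$.

A component of $D(W)$ has the form $\pi_W(S)$, where $S\subset W$ is a critical return domain of $A_n$. Let
$$S=T_0,\ T_1,\ \dots,\ T_k=W'$$
be its chain and put $t=t(W)$. By Lemma 2.3(3) we have $t<k$. Since $f^t$ has no critical point in $W$, the chain is regular up to time $t$. Hence $\pi_W(S)=T_t$.

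Consider the points $f^{k-i}(c)\in W'$, where $c\in T_i$ is a critical point and $i<k$. By Lemma 2.1(2) there are at most $b$ of them. Let $E\subset W'$ be the union of those intervals $\pi_{W'}^{-1}(G)$, $G\in\mathcal G$, which contain none of these points. By Lemma 3.2(1) the set $E$ is thick in $W'$. By Lemma 3.2(2) the set $f^{-(k-t)}(E)$ is thick in $T_t$. The constants depend only on $\delta_0$.

It remains to show that $T_t\cap f^{-(k-t)}(E)$ is disjoint from $D(T)$. Write a point of this set as $\pi_T(x)$ with $x\in T$. Then
$$R_n(x)\in S\qquad\text{and}\qquad R_n^2(x)\in Q,$$
where $Q$ is one of the intervals forming $E$. By Lemma 2.3(1), $Q$ is a component of $A_{n+1}$. Since $S\cap A_{n+1}=\emptyset$, the first return of $x$ to $A_{n+1}$ is $R_n^2(x)$.

Pull $Q$ back along this orbit. Inside the chain of $S$ no critical point is met, by the choice of $E$. Inside the chain of $T$ there are no critical points at all. So the return domain of $A_{n+1}$ containing $x$ is regular, and $x\notin S_{n+1}$. ∎ (Lemma 3.3)

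*Proof of Proposition 3.1.* Put $W_n=W$ and $W_m=R_m(W_{m+1})$ for $m<n$, so that $W_0=V$. Let $D_{-1}=V$ and $D_m=D(W_m)$. By Lemma 3.3,
$$D_{-1}\supset D_0\supset\dots\supset D_n,$$
and $V\setminus D_m$ is $\delta$-thick in each component of $D_{m-1}$.

Apply Lemma 3.2(1) to the restriction of $\psi=\pi_W^{-1}$ to each of these components. With $\theta=1-\delta'$ we get
$$|\psi(D_m)|\le\theta\,|\psi(D_{m-1})|,\qquad 0\le m\le n.$$
Finally $\psi(D_n)=S_n\cap W$ and $\psi(D_{-1})=W$. ∎ (Proposition 3.1)

## 4. Telemann Decomposition of Backward Orbits

We now prove Theorem B. Let $\Omega$ be the set of points whose orbit is dense in $X$ and which lie in $X$. The transfer operator of $f|X$ is
$$\mathcal Lu(x)=\sum_{y\in X,\ f(y)=x}\frac{u(y)}{|Df(y)|}.$$
A measure $h\,dx$ on $X$ is invariant if and only if $\mathcal Lh=h$ almost everywhere. Both images and preimages of null sets are null sets.

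The first Lemma is a known fact, compare [BL], [SV]. It follows quickly from Lemma 3.2.

**Lemma 4.1.** *Suppose that $|\Omega|>0$. If $E\subset X$ has positive measure, then almost every point of $X$ visits $E$ infinitely often. In particular, Lebesgue measure on $X$ is conservative and ergodic.*

*Proof.* Let $E^*$ be the set of points which visit $E$ at least once, so that $f^{-1}(E^*)\subset E^*$. By the Transitivity-Lemma, $|E^*\cap V|>0$. Pulling back to the members of $\mathcal G$ shows that $E^*$ is thick in $V$. By Lemma 3.2 it is then uniformly thick in every $G\in\mathcal G$, and in every entry domain of every such $G$.

A point $x\in\Omega$ lies in an entry domain of each $G\in\mathcal G$. By the Transitivity-Lemma these domains shrink to $x$ as $|G|\to0$. So $x$ is not a density point of $\Omega\setminus E^*$, and $|\Omega\setminus E^*|=0$.

No point of $\Omega$ visits $X\setminus\Omega$, so this set has measure zero. Hence almost every point of $X$ visits $E$. Since preimages of null sets are null, it does so infinitely often. ∎ (Lemma 4.1)

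For an open interval $J$, a point $x\in J$ and $0<s<1$ let
$$P_J^s(x)=\sum_\psi s^{\operatorname{order}(\psi)}\,|D\psi(x)|,$$
where the sum runs over all inverse branches on $J$.

Different branches of the same order have disjoint images. So the Koebe-Lemma shows that $P_V^s$ is finite. Let $x_*$ be the midpoint of $V$, and note that $P_V^s(x_*)\ge1$. Define, with values in $[0,\infty]$,
$$h_J(x)=\liminf_{s\uparrow1}\frac{P_J^s(x)}{P_V^s(x_*)},\qquad h(x)=\sup_{J\ni x}h_J(x).$$
When $J$ shrinks, $h_J(x)$ can only increase. Hence $h(x)=\lim h_{J_n}(x)$ for any open intervals $J_n\ni x$ shrinking to $x$. In particular $h$ is measurable.

A *continuation* of an inverse branch $\psi$ on $J$ is a composition $\varphi\circ\psi$, where $\varphi$ is an inverse branch on $\psi(J)$. Call a collection of inverse branches on $J$ *independent* if no two of its members have a common continuation. For such a collection $\{\psi_i\}$ the chain rule gives
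$$P_J^s(x)\ge\sum_i s^{\operatorname{order}(\psi_i)}\,P^s_{\psi_i(J)}(\psi_i(x))\,|D\psi_i(x)|.$$
By Fatou's Lemma,
$$\sum_i h_{\psi_i(J)}(\psi_i(x))\,|D\psi_i(x)|\le h_J(x).\tag{4.1}$$

Let $x\in X$ be different from the critical values. Apply (4.1) to the branches of order one, and let $J$ shrink to $x$. This gives
$$\mathcal Lh(x)\le h(x).\tag{4.2}$$
The problem is to show that $h$ is finite.

**Lemma 4.2.** *For each $n$ the inverse branches $\pi_W^{-1}$, where $W$ runs over the components of $A_n$, are independent.*

*Proof.* Take an inverse branch on $V$ and list its chain backwards as $V=J_0,J_1,\dots,J_k$. Its Telemann decomposition is given by $k_0=0$ and
$$k_{m+1}=\min\{j>k_m\mid J_j\subset A_m\},$$
as long as these numbers exist. In forward time, $k_{m+1}$ marks the last visit to $A_m$ before the moment marked by $k_m$.

Suppose that the branch is a continuation of $\pi_W^{-1}$. Put $W_n=W$ and $W_m=R_m(W_{m+1})$. The interval $W_{m+1}$ is a return domain of $A_m$, and the intermediate intervals of its chain are disjoint from $A_m$. By induction $J_{k_m}=W_m$ for $m\le n$. So the branch determines $W=J_{k_n}$. ∎ (Lemma 4.2)

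**Lemma 4.3.** *The function $h_V$ is bounded away from zero on compact subsets of $V$, and $\int_Vh_V\,dx<\infty$.*

*Proof.* By the Koebe-Lemma, $h_V(x)\le K(\tau)\,h_V(y)$ whenever $x$ and $y$ lie in an interval with space $\tau$ in $V$. Since $h_V(x_*)=1$, the function $h_V$ lies between two positive constants on each compact subset of $V$.

The members of $\mathcal G$ are components of $A_1$. Lemma 4.2 and (4.1) give
$$\sum_{G\in\mathcal G}h_V(\pi_G^{-1}(x_*))\,|D\pi_G^{-1}(x_*)|\le1.$$
The maps $\pi_G$ have uniformly bounded distortion. Therefore
$$\sum_{G\in\mathcal G}|G|\,\sup_Gh_V<\infty.$$

The convex hull of $G_{i,m}\cup G_{i,m+1}$ has length comparable to $|G_{i,m}|$ and has definite space in $V$. So the integral of $h_V$ over it is at most $C|G_{i,m}|\sup_{G_{i,m}}h_V$. These convex hulls, together with a compact subset of $V$, cover $V$. ∎ (Lemma 4.3)

Since $\pi_W$ maps $W$ onto $V$, integrating (4.1) for the collection of Lemma 4.2 gives
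$$\sum_{W}\int_Wh_W\,dx\le\int_Vh_V\,dx<\infty,\tag{4.3}$$
where $W$ runs over the components of $A_n$. The bound does not depend on $n$.

### Proof of Theorem B

*Case I* ($|\Omega|>0$). By Lemma 4.1 almost every point of $A_n$ returns to $A_n$. Hence $|A_{n+1}|=(1-\sigma_n)|A_n|$. By Proposition 3.1 the set $A=\bigcap A_n$ satisfies
$$|A|\ge|V|\prod_{n\ge1}(1-\theta^n)>0.$$

For $x\in A$ let $W_n(x)$ be the component of $A_n$ containing $x$. It is mapped into $V$ after at least $n$ steps, and the orbit of the periodic point $p_1$ avoids $V$. So $W_n(x)$ contains no preimage of $p_1$ of order at most $n$. The iterated preimages of $p_1$ are dense in $X$, so the intervals $W_n(x)$ shrink to $x$. Thus $h_{W_n(x)}(x)$ increases to $h(x)$, and (4.3) implies
$$\int_Ah\,dx<\infty.$$

Almost every $y\in X$ reaches, without passing through a critical point, a point $f^k(y)\in A$ at which $h$ is finite. By (4.2),
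$$h(y)\le|Df^k(y)|\,h(f^k(y)).$$
So $h$ is finite almost everywhere on $X$.

Let $u=h-\mathcal Lh\ge0$. Then $\sum_{k\ge0}\mathcal L^ku\le h$, and therefore
$$\int_Xu\,\sum_{k\ge0}1_A\circ f^k\,dx=\int_A\sum_{k\ge0}\mathcal L^ku\,dx\le\int_Ah\,dx<\infty.$$
By Lemma 4.1 the sum on the left is infinite almost everywhere. Hence $u=0$, and $h\,dx$ is invariant.

By Lemma 4.3 the density $h$ is bounded away from zero on some interval $J\subset X$. The inequality $h\ge\mathcal L^kh$ and the boundedness of $Df$ give a positive lower bound on each $f^k(J)$. Finitely many of these sets cover $X$, so $h$ is bounded away from zero.

Conservativity and ergodicity follow from Lemma 4.1. A conservative ergodic map has at most one equivalent σ-finite invariant measure, up to a constant factor, [A].

*Case II* ($|\Omega|=0$). By the Transitivity-Lemma, $X$ contains no smaller cycle of intervals and only countably many periodic points. The Attractor-Lemma then shows that almost no point of $X$ is recurrent. So the conservative part of $f|X$ is a null set. By Hopf's decomposition, [A],
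$$\sum_{k\ge0}\mathcal L^k1_X<\infty\quad\text{almost everywhere.}$$

Let $D\subset X$ be a small interval close to $p_1$. Let $D_k\subset X$ be its $k$-th pullback along the orbit of $p_1$. The intervals $D_k$ converge to this orbit. The functions $u_k=|Df^k|\,1_{D_k}$ satisfy $\mathcal Lu_k=u_{k-1}$ and $u_0=1_D$. Hence
$$\tilde h=\sum_{k\ge1}u_k+\sum_{k\ge0}\mathcal L^k1_D$$
is finite almost everywhere and satisfies $\mathcal L\tilde h=\tilde h$. Since $\tilde h\ge1$ on $D$, it is bounded away from zero on $X$ by the argument of Case I. ∎ (Theorem B)

*Proof of the Corollary.* Almost every point of the conservative part is recurrent. By the Attractor-Lemma and Lemma 4.1, this part consists, up to a null set, of the periodic points and the cycles with $|\Omega|>0$. Different cycles have disjoint interiors, and Theorem B applies to each of them. If $Q$ is the set of points of period $q$, then $\sum_{k<q}f^k_*(dx|Q)$ is a finite invariant measure equivalent to $dx|Q$. The sum of all these measures proves 1).

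For 2), normalize the density of Theorem B so that $h\ge1$. Then $\mathcal L^n1_X\le\mathcal L^nh=h$ almost everywhere, for all $n$. ∎ (Corollary)

## 5. Appendix

Throughout the appendix $f$ is multimodal and $X$ is a cycle of intervals. An interval $J\subset T$ has *space $\tau$* in $T$ if both components of $T\setminus J$ have length at least $\tau|J|$. The *distortion* of $\psi$ on $J$ is $\sup_{x,y\in J}|D\psi(x)|/|D\psi(y)|$.

**Non-Flatness-Lemma.** *There exists $C$ such that $\sup_J|Df|\le C\,|f(J)|/|J|$ for every interval $J\subset I$.*

This is immediate from the form of $f$ near the critical points.

**Transitivity-Lemma** ([P], [MS, Chapters III and IV]). *For every nondegenerate interval $J\subset X$ there exists $m$ with*
$$J\cup f(J)\cup\dots\cup f^m(J)=X.$$
*The set $X$ contains a critical point and infinitely many hyperbolic repelling periodic orbits.*

Several consequences have been used.

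- The iterated preimages of every point of $X$ are dense in $X$.
- For each $\epsilon>0$ there is $\delta>0$ such that all iterates of all intervals in $X$ of length at least $\epsilon$ have length at least $\delta$.
- In particular, no sufficiently short interval in $X$ is mapped into itself by an iterate. So $X$ contains only finitely many points of each period, and an infinite orbit in $X$ cannot converge to a periodic orbit.

**Attractor-Lemma** ([SV, Theorem E]). *For almost every $x\in I$ the set $\omega(x)$ is a periodic orbit, a cycle of intervals, or one of finitely many Cantor sets of Lebesgue measure zero.*

**Koebe-Lemma.** *Let $\psi$ be an inverse branch of order $k$ on $T$, and let $J$ have space $\tau$ in $T$.*

1. *If $\sum_{i<k}|f^i(\psi(J))|\le L$, then the distortion of $\psi$ on $J$ is bounded in terms of $\tau$, $L$ and $f$ only. This applies, with $L=|I|$, when these intervals are pairwise disjoint.*
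2. *There is an open interval $U\subset X$ such that, whenever $T\subset U$, the distortion of $\psi$ on $J$ is at most a constant $K(\tau)$ independent of $\psi$.*

When $f$ has negative Schwarzian derivative, as for the maps $q_t$, both statements are the classical Koebe principle. In general, 1) is the Koebe principle of [MS, Section IV.3] and [SV]. Statement 2) is deduced as follows.

Suppose first that some critical point $c\in X$ has an infinite orbit. Then $c$ is not in the basin of a periodic attractor. By [SV, Theorem D] it has a neighborhood such that $f^{k+1}$ has negative Schwarzian derivative at $x$ whenever $f^k(x)$ lies in this neighborhood. Let $U\subset X$ be an interval in this neighborhood whose closure contains no critical point. Then $f|U$ has bounded distortion, and the classical Koebe principle applies to $f\circ\psi^{-1}$.

Suppose next that all critical points in $X$ have finite orbits. Since $f(X)=X$, so do the points of $\partial X$. Choose an open interval $B\subset X$ which misses all these orbits. Every chain ending in $B$ and starting in an interval which meets $X$ is regular and lies in $X$.

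Apply Lemma 2.2, whose proof does not use the Koebe-Lemma, inside $B$. It gives a nice interval $V_0$ with arbitrarily small return domains $U$. By 1) and Lemma 2.1, the first entry maps to $V_0$ and to $U$ have distortion bounded independently of $U$, on all their domains in $X$. For $U$ one applies 1) to the composition with $U\to V_0$, for which the sum of lengths is at most $2|I|$.

The first return map of $U$ is the map $U\to V_0$, followed if necessary by a first entry to $U$. Its derivative is therefore at least $|V_0|/(C\ell)$, where $\ell$ is the largest length among $U$ and its entry domains in $X$. By the Transitivity-Lemma, $\ell\to0$ as $|U|\to0$. Fix $U$ so small that this derivative is at least $2$.

Along any chain ending in $U$, the intervals contained in $U$ now shrink at least geometrically in backward time. The piece of the chain between two consecutive ones lies, with bounded distortion, in the chain of a return domain, whose total length is at most $|I|$. The piece before the earliest one consists of pairwise disjoint intervals. So the total length of the chain is uniformly bounded, and 1) applies.

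*Constants.* The letter $C$ stands for positive constants, possibly different at each occurrence, which may depend on $f$ and $V$ but not on the level $n$ or on the chain. The notation $a\asymp a'$ means $a/C\le a'\le Ca$.
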